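\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tw}{\tilde w}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\norm}[1]{\lVert #1 \rVert}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title{The sharp exponent for the degree of CR maps of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every $n\geq 2$ the largest degree of a rational proper
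map from the unit ball in $\C^n$ to the unit ball in $\C^N$ is
$N^{n/(n-1)-o(1)}$ as $N\to\infty$. Upper bounds with this exponent are due
to Meylan for $n=2$ and to Chen, Gao, Yin and Yuan for $n\geq 3$, while the
recent counterexamples to D'Angelo's degree conjecture reach the exponent
$1+1/(n(n-1))$. We close the gap between the exponents in all dimensions by
constructing polynomial embeddings of nearly maximal degree. The main step
is a nearly optimal rank estimate for multinomial sums restricted to the
hyperplane $x_1+\cdots+x_n=1$.
\end{abstract}

\keywords{CR mappings of spheres, proper holomorphic mappings, degree
estimates, Hermitian forms}
\subjclass[2020]{32H35, 32H02, 05A19}

\maketitle

\section{Introduction}

We study how large the degree of a rational proper holomorphic map
$f\colon\B^n\to\B^N$ between unit balls can be, when $n\geq2$ is fixed and
$N$ is large. The degree of $f=p/q$, written in lowest terms, is the larger
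of the degrees of $p$ and $q$. Let $D_n(N)$ be the largest degree that
occurs. We prove the following theorem.

\begin{thm}\label{thm:main}
Let $n\geq2$ and $\epsilon>0$. For all sufficiently large $N$ there is a
proper polynomial embedding $f\colon\B^n\to\B^N$ with
\[
\deg f\geq N^{\frac{n}{n-1}-\epsilon}.
\]
\end{thm}

The exponent cannot be improved, even for rational maps. For $N\geq n$ one has
\begin{equation}\label{eq:upper}
D_n(N)\leq
\begin{cases}
\frac{N(N-1)}{2} & \text{if $n=2$},\\[2pt]
\frac{N-1}{n-1}\bigl((n-1)!\,N\bigr)^{1/(n-1)} & \text{if $n\geq3$}.
\end{cases}
\end{equation}
The first inequality is due to Meylan \cite{M}, and the second to Chen, Gao,
Yin and Yuan \cite[Theorem 1.1]{CGYY}. Together with
Theorem~\ref{thm:main} they determine the exponent of growth.

\begin{cor}\label{cor:exponent}
For every $n\geq2$,
\[
\lim_{N\to\infty}\frac{\log D_n(N)}{\log N}=\frac{n}{n-1}.
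\]
The limit is the same if only polynomial maps, or only polynomial
embeddings, are allowed.
\end{cor}

The proof of Theorem~\ref{thm:main} is self-contained, and
\eqref{eq:upper} is needed only for the corollary. We do not decide whether
$D_n(N)$ is bounded below by a positive multiple of $N^{n/(n-1)}$.

Let us recall how the problem developed. Faran \cite{Fa} classified the
sufficiently smooth proper maps from $\B^2$ to $\B^3$ and found that
$D_2(3)=3$. Forstneri\v{c} \cite{Fo} proved that for $n\geq2$ enough boundary
regularity forces a proper map between balls to be rational, and that
$D_n(N)$ is finite. D'Angelo conjectured the bounds $2N-3$ for $n=2$ and
$(N-1)/(n-1)$ for $n\geq3$; see the book \cite{D21}. For monomial maps the
question is about polynomials with nonnegative coefficients that equal $1$
on a hyperplane. In that case the bounds are true and sharp, by work of
D'Angelo, Kos and Riehl \cite{DKR} for $n=2$ and of Lebl and Peters
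\cite{LP1,LP2} for $n\geq3$. For general rational maps they hold when
$(n,N)=(2,4)$ by \cite{HSY}, and when $3\leq n\leq N<n^2+\binom{n-2}{2}$ by
\cite{CGYY}. Before \cite{CGYY}, the general upper bound for $n\geq3$ was the
quadratic one of D'Angelo and Lebl \cite{DL}.

The conjecture has now been disproved. Grundmeier \cite{G} gave explicit
counterexamples, and maps from $\B^2$ with degree of order $N^{3/2}$. Chen,
Gao, Yin and Yuan \cite[Theorem 1.3]{CGYY} showed that
$D_n(N)\geq c_nN^{1+1/(n(n-1))}$ for every $n\geq2$ and large $N$. For $n=3$,
for instance, these results leave the exponent between $7/6$ and $3/2$.

Our construction begins with two devices from \cite{G}; see also \cite{CGYY}.
One is to let many inputs share the components of a single homogeneous
sphere map. The other is to feed outputs back as inputs, as in the Whitney
maps. Sharing components produces a Hermitian form that has to be
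cancelled on the sphere, and the number of squares needed for this limits
the degree. Our main task is to show that this number is not much larger
than the number of inputs. We state the estimate in
Section~\ref{sec:completions}. In Sections~\ref{sec:splines}
and~\ref{sec:sums} we place the form in a larger family, which is stable
under a subdivision procedure. The estimate then follows by induction in
Section~\ref{sec:proof}.

\section{Completions and circuits}\label{sec:completions}

Fix $n\geq2$. We write $\N=\{0,1,2,\ldots\}$, $\one=(1,\ldots,1)$, and
$e_1,\ldots,e_n$ for the standard basis of $\Z^n$. For a multi-index
$\alpha$ we put $|\alpha|=\sum\alpha_j$ and
$\norm{\alpha}_\infty=\max|\alpha_j|$. Constants in the $O$-notation depend
only on $n$ unless we say otherwise.

\begin{defn}
Let $X(z)$ be a matrix of holomorphic polynomials on $\C^n$ with $M$
columns. A \emph{completion} of $X$ is a matrix $Y(z)$ of holomorphic
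polynomials such that, for some constant $c>0$,
\[
\norm{u}^2=c\norm{X(z)u}^2+\norm{Y(z)u}^2
\qquad\text{for all $u\in\C^M$ and $\norm{z}=1$}.
\]
We denote by $\kappa(X)$ the least number of rows of a completion.
\end{defn}

\begin{lemma}\label{lem:rules}
Let $X$ have $M$ columns.
\begin{enumerate}[(i)]
\item If $X$ is constant, then $\kappa(X)\leq M$.
\item If $X=X_1X_2$, then $\kappa(X)\leq\kappa(X_1)+\kappa(X_2)$.
\item If $X$ is block diagonal with blocks $X_i$, then
$\kappa(X)\leq M+\sum\kappa(X_i)$.
\item A single monomial satisfies $\kappa(z^\beta)\leq(n-1)|\beta|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take $Y=(I-cX^*X)^{1/2}$ with $c$ small. For (ii), apply the
identity for $X_1$ to the vector $X_2u$ and substitute into the identity for
$X_2$. For (iii), adding the identities for the blocks gives a completion of
$\bigoplus\sqrt{c_i}X_i$. We obtain $X$ from this matrix by multiplying on
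the right by a constant matrix, so (i) and (ii) apply. Finally, $z_j$ is
completed by the other $n-1$ coordinates, and (iv) follows from (ii).
\end{proof}

Completions give sphere maps through the telescoping sum behind the Whitney
maps; compare \cite{D88} and \cite{G}.

\begin{prop}\label{prop:whitney}
Let $g$ be a nonconstant monomial and let $I_M$ be the identity matrix of
size $M$. For every $N\geq\kappa(gI_M)+n+1$ there is a proper polynomial
embedding $\B^n\to\B^N$ of degree at least $M\deg g$.
\end{prop}

\begin{proof}
Take a completion $Y$ of $gI_M$ with $\kappa(gI_M)$ rows, and let $c$ be its
constant. Put $v=\sqrt c\,g$ and $u=(1,v,\ldots,v^{M-1})$. On the sphere,
\[
\norm{Yu}^2=(1-|v|^2)\norm{u}^2=1-|v^M|^2 .
\]
Hence $f=(z,v^M,Yu,0,\ldots,0)/\sqrt2$ maps the sphere to the sphere. It is
proper by the maximum principle, and its first $n$ components make it an
embedding.
\end{proof}

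With $M=d^{n-1}$ and $\deg g\geq d$ we get degree at least $d^n$. Our goal is
therefore to find such a $g$ with $\kappa(gI_M)\leq M^{1+o(1)}$. We will reduce
this to the same problem for monomials of smaller degree. The matrices that
occur in the reduction are of the following kind.

\begin{defn}
A \emph{circuit} of \emph{size} $S$, \emph{depth} $h$ and \emph{degree} $d$
in the variable $w\in(\C^*)^n$ is a product
\[
U(w)=A_hE_h(w)A_{h-1}\cdots A_1E_1(w)A_0 .
\]
Here the $A_i$ are constant matrices, the $E_i(w)$ are diagonal matrices
whose diagonal entries are Laurent monomials $w^\beta$ with
$\norm{\beta}_\infty\leq d$, and every matrix has at most $S$ rows and columns.
\end{defn}

All three parameters are upper bounds, since identity factors may be
inserted. Composing two circuits adds their depths and takes the maximum of
their sizes. Running circuits side by side, on the same or on different
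inputs, adds their sizes and takes the maximum of their depths. In both cases
the degree is the maximum of the degrees. Spaces of polynomials are
identified with spaces of coefficient vectors.

Let $\sP_m$ be the space of polynomials of degree at most $m$ in $n-1$
variables, and write $\beta'=(\beta_2,\ldots,\beta_n)$. The following is our
rank estimate.

\begin{thm}\label{thm:rank}
For every $\epsilon>0$ there is a constant $C=C(n,\epsilon)$ with the
following property. For all integers $m\geq1$ and $K\geq0$ there are circuits
$U$ and $V$ of size $Cm^{n-1+\epsilon}$, depth $C$ and degree $Cm$ such that
\begin{equation}\label{eq:rank}
\sum_{|\beta|=K}\binom{K}{\beta}|z^\beta|^2\,|p(\beta')|^2
=\langle U(z)p,V(z)p\rangle
\end{equation}
for all $p\in\sP_m$ and all $z\in(\C^*)^n$ with $\norm{z}=1$.
\end{thm}

Note that the bounds do not depend on $K$, and that $\dim\sP_m$ is already of
order $m^{n-1}$. The left hand side of \eqref{eq:rank} is the squared norm on
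the $m$th osculating space of the homogeneous sphere map of degree $K$. In a
different frame it is the form used in \cite[Section 4]{G}, where it is
completed by a number of squares of order $m^{2(n-1)}$.

\section{Splines}\label{sec:splines}

Let $\sR$ be the ring of polynomials in $\lambda=(\lambda_1,\ldots,\lambda_n)$
that depend only on the differences $\lambda_i-\lambda_j$. It is the
polynomial ring in the $n-1$ variables
\[
\xi_j=\lambda_j-\lambda_1,\qquad j=2,\ldots,n .
\]
For $j\geq2$ the degree in $\xi_j$ is the same as the degree in $\lambda_j$.
Let $J\subset\{1,\ldots,n\}$ be nonempty, let $w\in(\C^*)^n$, and put
$W=w_1\cdots w_n$. For a tuple $P=(P_i)_{i\in J}$ of elements of $\sR$ we set
\[
P_i^w(\lambda)=w^{\lambda-\lambda_i\one}P_i(\lambda),\qquad\lambda\in\Z^n .
\]
These functions do not change when a multiple of $\one$ is added to
$\lambda$. The degree of $P$ is the largest degree of its entries.

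\begin{defn}
Let $b\in\N$. We call $P$ a \emph{$J$-spline at $w$ with overlap $b$} if
\[
P_i^w(\lambda)=P_l^w(\lambda)
\qquad\text{whenever $i,l\in J$, $\lambda\in\Z^n$ and
$|\lambda_i-\lambda_l|\leq b$}.
\]
Equivalently, for distinct $i,l\in J$ and integers $|t|\leq b$,
\begin{equation}\label{eq:glue}
P_i=W^tP_l\qquad\text{on the hyperplane $\lambda_i-\lambda_l=t$}.
\end{equation}
\end{defn}

If $J$ has one element, a spline is just a polynomial. In general we think of
$P$ as a single function, given by $P_i^w$ near the cone where $\lambda_i$ is
the smallest of the coordinates indexed by $J$. Overlapping formulas of this
kind are familiar from vector partition functions \cite{DM}.

Given a parameter $m\geq1$, we call a circuit \emph{elementary} if it has
size $O(m^{n-1})$, depth $O(1)$ and degree $O(m)$. Every constant linear map
between spaces of tuples of degree $O(m)$ is elementary. If such a map is
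defined only on a subspace, we extend it linearly in any way. The following
operations take splines to splines. They are elementary as long as all
degrees and translations are $O(m)$.

\begin{enumerate}[(a)]
\item Multiplication of all entries by an element of $\sR$, or by a Laurent
monomial in $w$. This preserves the overlap.
\item \emph{Translation} by $\sigma\in\Z^n$, which replaces $P_i(\lambda)$ by
$w^{\sigma-\sigma_i\one}P_i(\lambda+\sigma)$, and hence $P_i^w(\lambda)$ by
$P_i^w(\lambda+\sigma)$. The overlap decreases by at most
\[
\osc_J\sigma=\max_{i,l\in J}|\sigma_i-\sigma_l| .
\]
We only use it when $\osc_J\sigma$ is at most the overlap.
\item For $1\in J$ and $j\notin J$, a linear operator on polynomials in
$\xi_j$, applied to all entries with the other $\xi$ variables as parameters.
This preserves the overlap, because the equations of the hyperplanes in
\eqref{eq:glue} do not involve $\xi_j$.
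\end{enumerate}

We also need to add entries to a spline, and to divide splines with
remainder.

\begin{lemma}\label{lem:extend}
Let $J\subset J'$ and $b\leq m$. There is an elementary circuit that extends
every $J$-spline of degree at most $m$ and overlap $2^nb$ to a $J'$-spline of
degree $O(m)$ and overlap $b$, keeping the given entries. It does not raise
the degree in $\lambda_j$ for any $j\notin J'$.
\end{lemma}

\begin{proof}
It is enough to add one index $i$ while passing from overlap $2b$ to overlap
$b$, and to repeat this fewer than $n$ times. Use the coordinates
$y_l=\lambda_i-\lambda_l$, $l\neq i$. We need $P_i=W^tP_l$ on $\{y_l=t\}$ for
all $l\in J$ and $|t|\leq b$. These requirements are consistent. Indeed, where
$y_l=t$ and $y_{l'}=t'$ we have $\lambda_l-\lambda_{l'}=t'-t$, so
$W^tP_l=W^{t'}P_{l'}$ there by \eqref{eq:glue}.

Let $\Lambda_t$ be the Lagrange polynomials for the points $-b,\ldots,b$.
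Start with $P_i=0$, and for each $l\in J$ in turn add to $P_i$ the polynomial
\[
\sum_{|t|\leq b}\Lambda_t(y_l)\,\bigl(W^tP_l-P_i\bigr)\big|_{y_l=t}.
\]
This enforces the requirements for $l$. By consistency, the added polynomial
vanishes on all hyperplanes treated earlier. Each step raises the degree by at
most $2b$. It does not raise the degree in $y_j$ for $j\notin J\cup\{i\}$, and
that is the degree in $\lambda_j$. Apart from constant linear maps, a step
multiplies $2b+1$ polynomials of degree $O(m)$ in $n-2$ variables by the
monomials $W^t$. It is therefore elementary.
\end{proof}

Put $C_0=4\cdot2^{n^2}$.

\begin{lemma}\label{lem:divide}
Let $J=\{1,\ldots,k\}$, let $1\leq\ell\leq m$ and $0\leq s\leq\ell$ be
integers, and put
\[
\mu_j=\prod_{t=-s}^{s}(\xi_j-t),\qquad j=2,\ldots,k .
\]
Let $P$ be a $J$-spline with overlap $C_0s$, of degree at most $m$, and of
degree at most $\ell$ in each $\xi_j$ with $j>k$. Then
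\[
P=P^{(0)}+\sum_{j=2}^k\mu_jP^{(j)},
\]
where $P^{(0)}$ is a $J$-spline of degree $O(\ell)$ and overlap $C_0\ell$, and
$P^{(2)},\ldots,P^{(k)}$ are $J$-splines of degree $O(m)$ and overlap $4s$. All
of them are obtained from $P$ by elementary circuits.
\end{lemma}

\begin{proof}
Put $b_i=4s\cdot2^{n(k-i)}$ and $B=2^nC_0\ell$, so that $b_0\leq C_0s$. We
remove the entries of $P$ one at a time. At the start of stage
$i\in\{1,\ldots,k\}$, the remaining spline, still called $P$, has overlap
$b=b_{i-1}$ and satisfies $P_1=\cdots=P_{i-1}=0$. It has degree $O(m)$, and
degree at most $\ell$ in each $\xi_j$ with $j>k$. By \eqref{eq:glue} we can
write $P_i=\nu_bp$, where
\[
\nu_b=\prod_{l<i}\prod_{t=-b}^{b}(\lambda_i-\lambda_l-t).
\]

The ideal $I=(\mu_2,\ldots,\mu_k)$ of $\C[\xi_2,\ldots,\xi_k]$ is the ideal of
the grid $\{-s,\ldots,s\}^{k-1}$. Since $b\geq2s$, the polynomial
$\nu_B/\nu_b$ has no zero on this grid, so it has an inverse modulo $I$.
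Multiply $p$ by this inverse and let $p_0$ be the remainder on division by
$\mu_2,\ldots,\mu_k$. One more division gives
\[
P_i=\nu_Bp_0+\sum_{j=2}^k\mu_j\,\nu_bp_j .
\]
The polynomials $p_0$ and $p_j$ depend linearly on $P_i$, and they have degree
at most $\ell$ in each of $\xi_{k+1},\ldots,\xi_n$. Moreover
$\deg(\nu_Bp_0)=O(\ell)$ and $\deg(\nu_bp_j)=O(m)$.

The tuples $(0,\ldots,0,\nu_Bp_0)$ and $(0,\ldots,0,\nu_bp_j)$ are
$\{1,\ldots,i\}$-splines with overlaps $B$ and $b$. Lemma~\ref{lem:extend}
extends them to $J$-splines with overlaps $C_0\ell$ and $b_i$ and with degrees
$O(\ell)$ and $O(m)$. These are the contributions of stage $i$ to $P^{(0)}$ and
$P^{(j)}$. Subtract them from $P$, the latter multiplied by $\mu_j$. What
remains has overlap $b_i$, its first $i$ entries vanish, and it satisfies the
degree conditions for the next stage. After stage $k$ nothing remains, and
$b_i\geq4s$ at every stage.
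\end{proof}

In the variables $\xi_j$ with $j\notin J$ we will use an exact formula for
products. It is a variant of multiplication by the Chinese remainder theorem,
and its proof uses the minimal bases of Forney \cite{Forney}. We write
$y^{\underline t}=y(y-1)\cdots(y-t+1)$.

\begin{lemma}\label{lem:split}
Let $r$ and $\ell$ be positive integers with $L=r\ell>2m$. Put
\[
\Pi(y)=y^{\underline L},\qquad
\pi_\omega(y)=(y-\omega\ell)^{\underline\ell},\qquad
\Pi_\omega=\Pi/\pi_\omega,\qquad \omega=0,\ldots,r-1 .
\]
There are linear maps $X_\omega,Y_\omega$, $0\leq\omega\leq2r$, from
polynomials in $y$ of degree at most $m$ to polynomials of degree less than
$\ell$, such that
\[
pq=\sum_{\omega=0}^{r-1}\Pi_\omega\,(X_\omega p)(Y_\omega q)
+\sum_{\omega=r}^{2r}\Pi\,(X_\omega p)(Y_\omega q).
\]
\end{lemma}

\begin{proof}
For $\omega<r$ let $X_\omega p$ and $Y_\omega q$ be the residues of
$p/\Pi_\omega$ and of $q$ modulo $\pi_\omega$. The difference between $pq$ and
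the first sum is divisible by every $\pi_\omega$ and has degree less than
$L+\ell$. It is thus equal to $\Pi\cdot H(p,q)$, where $H$ is bilinear with
values of degree less than $\ell$. Regard $H$ as a matrix over $\C[y]$. Its
rank over $\C(y)$ is at most $r+1$, because $\Pi H$ is a sum of $r+1$ matrices
of rank at most one.

The columns of $H$ therefore generate a free $\C[y]$-module of rank at most
$r+1$. Choose a basis $(v_i)$ for which the sum of the degrees is smallest. The
leading coefficient vectors of the $v_i$ are linearly independent, since a
relation among them would let us lower the degree of one $v_i$. Hence
$\deg\sum f_iv_i=\max(\deg f_i+\deg v_i)$ for all polynomials $f_i$. Expanding
the columns in this basis writes $H$ as a sum of at most $r+1$ products of a
column and a row, both of degree less than $\ell$. These define the remaining
maps.
\end{proof}

\section{Multinomial sums}\label{sec:sums}

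We use the convention that $1/t!=0$ for negative integers $t$. For $K\in\Z$,
$a\in\N^n$ and $\alpha\in\Z^n$ put
\[
c_K(\alpha)=\frac{(-1)^{|\alpha|}}{\alpha!\,(K-|\alpha|)!},
\qquad
\chi_a(\alpha)=\prod_{j=1}^n\chi_{a_j}(\alpha_j),
\qquad
\chi_t(y)=\prod_{i=1}^{t}\Bigl(1-\frac yi\Bigr).
\]
For $K\geq0$ the $c_K(\alpha)$ are the coefficients of
$(1-x_1-\cdots-x_n)^K/K!$. The polynomial $\chi_t$ equals $1$ at $0$ and
vanishes at $1,\ldots,t$. For $\sigma\in\N^n$ and $t\in\N$ we have
\begin{equation}\label{eq:shift}
\alpha^{\underline\sigma}\,c_K(\alpha)
=(-1)^{|\sigma|}c_{K-|\sigma|}(\alpha-\sigma),
\qquad
c_{K-t}(\alpha)=(K-|\alpha|)^{\underline t}\,c_K(\alpha),
\end{equation}
where $\alpha^{\underline\sigma}=\prod\alpha_j^{\underline{\sigma_j}}$. Let
\[
Z_J=\{\alpha\in\N^n:\alpha_i=0\text{ for some }i\in J\}.
\]
From now on $w,\tw\in(\C^*)^n$ and $x_j=w_j\tw_j$.

\begin{defn}
A \emph{multinomial sum of type $J$ and order $m$} is given by the following
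data:
\begin{itemize}
\item a vector $a\in\N^n$ with $a_j=0$ for $j\notin J$, and an integer $K$ with
$\bigl|K-|a|\bigr|\leq m$;
\item a set $\Omega$ of \emph{nodes} $\tau\in\Z^n$ with
$\norm{\tau}_\infty\leq m$;
\item for each node, a polynomial $F_\tau$ in $n$ variables of degree at most
$m$.
\end{itemize}
A pair $(P,Q)$ is \emph{admissible} if $P$ and $Q$ are $J$-splines at $w$ and
at $\tw$ respectively, of degree at most $m$ and with overlap
$2\max_{\tau\in\Omega}\osc_J\tau$. The value of the sum at such a pair is
\begin{equation}\label{eq:sum}
G(P,Q)=x^{-a}\sum_{\tau\in\Omega}\sum_{\alpha\in Z_J}
c_K(\alpha)\chi_a(\alpha)F_\tau(\alpha)\,
P_i^w(\tau+\alpha)\,Q_i^{\tw}(\tau+\alpha),
\end{equation}
where in each term $i\in J$ is an index with $\alpha_i=0$. Because of the
overlap, the choice of $i$ does not matter.

A \emph{representation} of $G$ is a pair of circuits $U,V$ such that
\[
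G(P,Q)=\bigl(U(w)P\bigr)\cdot\bigl(V(\tw)Q\bigr)
\]
whenever $(P,Q)$ is admissible and $x_1+\cdots+x_n=1$. The dot is the standard
bilinear product.
\end{defn}

No bound is imposed on $a$, and all our estimates are uniform in $a$. The form
in Theorem~\ref{thm:rank} will be a sum of type $\{1\}$ with one node. For an
example of another type take $n=2$, $J=\{1,2\}$, $a=(1,1)$, $K=2$ and the
single node $0$, and let all the polynomials equal $1$. Then
$G=(1-x_1^2-x_2^2)/(2x_1x_2)$, which is $1$ on the line $x_1+x_2=1$. For
general $a\in\N^2$ and $K=|a|$ this cancellation is a form of the
Chaundy--Bullard identity; see \cite{KS}. The next lemma extends it to all
multinomial sums.

\begin{lemma}\label{lem:base}
Every multinomial sum of order $m$ has a representation of size
$O(m^{O(1)})$, depth $O(1)$ and degree $O(m)$.
\end{lemma}

\begin{proof}
There are $O(m^n)$ nodes, so we may treat one node $\tau$ at a time. For
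$i\in J$ consider the polynomial $w^{\tau-\tau_i\one}P_i(\tau+\alpha)$ on the
hyperplane $\alpha_i=0$. By \eqref{eq:glue} these polynomials agree on the
pairwise intersections of the hyperplanes. Hence they are the restrictions of
one polynomial $\hat P(\alpha)$ of degree at most $m$. Namely, a monomial that
omits some $\alpha_i$ with $i\in J$ gets its coefficient from the $i$th
polynomial, and all other monomials get the coefficient zero. Each coefficient
of $\hat P$ is a constant linear function of $P$ times a Laurent monomial in
$w$ with exponents $O(m)$. In \eqref{eq:sum} we have
$P_i^w(\tau+\alpha)=w^\alpha\hat P(\alpha)$. Define $\hat Q$ in the same way.

We claim that for every polynomial $f$ of degree at most $3m$, the function
\begin{equation}\label{eq:short}
x^{-a}\sum_{\alpha\in Z_J}c_K(\alpha)\chi_a(\alpha)f(\alpha)x^\alpha
\end{equation}
agrees on the hyperplane $x_1+\cdots+x_n=1$ with a Laurent polynomial whose
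exponents are $O(m)$. Granting this, apply it to $F_\tau$ times each monomial
of degree at most $2m$. The contribution of $\tau$ becomes a linear combination
of $O(m^{3n})$ products of a coefficient of $\hat P$, a coefficient of
$\hat Q$, and a monomial $w^\beta\tw^\beta$ with $\norm{\beta}_\infty=O(m)$.
This is the required representation.

To prove the claim we may assume $K\geq0$. If $\alpha\in\N^n\setminus Z_J$ and
$c_K(\alpha)\chi_a(\alpha)\neq0$, then $\alpha\geq a$ coordinatewise and
$|\alpha|\leq|a|+m$. Such terms have the required form, so we may extend the
sum in \eqref{eq:short} to all of $\N^n$. Put $\rho=1-x_1-\cdots-x_n$ and
$\theta_j=x_j\,\partial/\partial x_j$. From
$\chi_t(y)=\sum_{i=0}^t(-1)^i\binom yi$ and
$\binom{\theta_j}{i}=\frac{x_j^i}{i!}(\partial/\partial x_j)^i$ we obtain
\[
\sum_{\alpha\in\N^n}c_K(\alpha)\chi_a(\alpha)f(\alpha)x^\alpha
=f(\theta)\chi_a(\theta)\frac{\rho^K}{K!}
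=\sum_{0\leq\beta\leq a}f(\theta)\,
\frac{x^\beta\rho^{K-|\beta|}}{\beta!\,(K-|\beta|)!}.
\]
The terms with $K-|\beta|>3m$ vanish on $\rho=0$. In the other terms
$|a-\beta|\leq4m$, so all their exponents are within $O(m)$ of $a$.
\end{proof}

The next two lemmas describe the terms that we will set aside during the
induction.

\begin{lemma}\label{lem:few}
Let $a\in\N^n$. Consider a linear combination, with constant coefficients, of
products $x^{-a}P_i^w(\lambda)Q_i^{\tw}(\lambda)$, where $P$ and $Q$ have
degree $O(m)$. Suppose that $\norm{\lambda-a}_\infty=O(m)$ and $a_i=O(m)$ in
every term. Then the combination equals $(U(w)P)\cdot(V(\tw)Q)$ for elementary
circuits $U$ and $V$.
\end{lemma}

\begin{proof}
In each term replace $\lambda$ by $\lambda-\lambda_i\one$. The new point is
still within $O(m)$ of $a$, and its $i$th coordinate is zero. After collecting
terms, only $O(m^{n-1})$ pairs $(i,\lambda)$ remain. For each of them,
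$w^{-a}P_i^w(\lambda)=w^{\lambda-a}P_i(\lambda)$ is a constant linear function
of $P$ times a Laurent monomial with exponents $O(m)$. The same holds for $Q$.
\end{proof}

By a \emph{lower term} for the type $J$ we mean an expression $G'(P',Q')$,
where $G'$ is a multinomial sum of order $O(m)$ whose type is a proper subset
of $J$, and $(P',Q')$ is an admissible pair obtained from $P$ and $Q$ by
elementary circuits. A factor $x^\beta$ with $\norm{\beta}_\infty=O(m)$ can
always be absorbed into $P'$ and $Q'$ by operation (a). We write
$\alpha_J=(\alpha_j)_{j\in J}$.

\begin{lemma}\label{lem:lower}
Let $G$ be a multinomial sum of type $J$ and order $m$.
\begin{enumerate}[(i)]
\item If every $F_\tau$ vanishes on $\{\alpha_J=0\}$, then $G(P,Q)$ is a sum of
at most $n$ lower terms. If moreover $J$ has one element, then $G=0$.
\item Let $j\in J$, and let $G^*$ be obtained from $G$ by replacing $a_j$ with
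a nonnegative integer $a_j^*=a_j+O(m)$. Then
$G(P,Q)-x_j^{a_j^*-a_j}G^*(P,Q)$ is a sum of at most $n$ lower terms.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $F_\tau=\sum_{j\in J}\alpha_jF_{\tau,j}$ with
$\deg F_{\tau,j}\leq m$, and consider the part of $G$ that belongs to one $j$.
Its nonzero terms have $\alpha_j\neq0$. Hence it vanishes if $J=\{j\}$, and
otherwise it is a sum over $Z_{J\setminus\{j\}}$ with indices $i\neq j$. Put
$a'=a-a_je_j$ and $\sigma=(a_j+1)e_j$. The polynomial $\alpha_j\chi_a(\alpha)$
is a constant multiple of $\alpha^{\underline\sigma}\chi_{a'}(\alpha)$. Apply
the first identity in \eqref{eq:shift} and substitute $\alpha+\sigma$ for
$\alpha$. For $i\neq j$ we have
\[
P_i^w(\lambda+\sigma)=w^\sigma(P_i')^w(\lambda),
\qquad\text{where } P_i'(\lambda)=P_i(\lambda+\sigma).
\]
The tuple $P'$ is a $(J\setminus\{j\})$-spline with the same overlap as $P$,
and it is obtained from $P$ by a constant linear map. Treat $Q$ likewise. Since
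$x^{-a}x^\sigma=x_jx^{-a'}$, our part of $G$ equals $x_jG'(P',Q')$ for a sum
$G'$ of type $J\setminus\{j\}$. This sum has the same nodes as $G$ and the
parameters $a'$ and $K'=K-a_j-1$. As $K'-|a'|=K-|a|-1$, it has order $m+1$.

(ii) Let $t=\min(a_j,a_j^*)$. The difference $\chi_{a_j}-\chi_{a_j^*}$ is
$\chi_t$ times a polynomial of degree $O(m)$ that vanishes at $0$. Apply (i)
with $t$ in place of $a_j$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

The following lemma is the induction step. It cuts a sum of order $m$ into
$O(r^{n-1})$ sums of order $O(m/r)$, so that the total number of inputs of
these sums is still $O(m^{n-1})$.

\begin{lemma}\label{lem:step}
Let $G$ be a multinomial sum of type $J$ and order $m$, and let
$1\leq r\leq m$ be an integer. On admissible pairs, $G(P,Q)$ is a sum of
$O(r^{n-1})$ terms, each of one of the following kinds:
\begin{enumerate}[(A)]
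\item $(U(w)P)\cdot(V(\tw)Q)$ with elementary circuits $U$ and $V$;
\item a lower term;
\item $G'(P',Q')$, where $G'$ is a multinomial sum of any type and of order
$O(m/r)$, and $(P',Q')$ is an admissible pair obtained from $P$ and $Q$ by
elementary circuits.
\end{enumerate}
Here ``elementary'' always refers to the parameter $m$.
\end{lemma}

\begin{proof}
The definitions are symmetric in the coordinates, so assume that
$J=\{1,\ldots,k\}$ and that $a_1$ is the largest entry of $a$. Let $C_1$ be a
constant depending only on $n$, to be chosen in Step 1. If $a_1\leq C_1m$, then
all points $\tau+\alpha$ that contribute to \eqref{eq:sum} have coordinates
$O(m)$, and $G(P,Q)$ is of kind (A) by Lemma~\ref{lem:few}. Assume therefore
that $a_1>C_1m$.

We modify the sum in four steps. After applying an elementary circuit to the
splines we keep the names $P$ and $Q$. The earlier lemmas are used with
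parameters of size $O(m)$ in place of $m$.

\smallskip
\emph{Step 1: normalization.}
Adding a multiple of $\one$ to a node changes neither the sum nor $\osc_J$ of
the node. So we may assume that $\tau_1=0$ and $\norm{\tau}_\infty\leq2m$. If two
nodes come to coincide, here or below, we add their polynomials. Translating
both splines by $\sigma$ and replacing each node $\tau$ by $\tau-\sigma$ also
leaves the sum unchanged. With $\sigma=-2m\sum_{j>k}e_j$ we lose no overlap and
obtain $0\leq\tau_j\leq4m$ for $j>k$.

For each node put $\tau''=\sum_{j>k}\tau_je_j$, and substitute $\alpha-\tau''$
for $\alpha$ in its inner sum. This does not affect $\chi_a(\alpha)$ or the
coordinates $\alpha_J$. By \eqref{eq:shift}, $c_K(\alpha-\tau'')$ is
$c_{K+4nm}(\alpha)$ times a polynomial of degree $4nm$. We rename $K+4nm$ as
$K$. We now have a sum of order $O(m)$ whose nodes are supported in the
coordinates $2,\ldots,k$.

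By Lagrange interpolation in $\xi_2,\ldots,\xi_k$ there is a $\Phi\in\sR$ of
degree $O(m)$ such that $\Phi(\tau+\alpha)=F_\tau(\alpha)$ for every node
$\tau$ and every $\alpha$ with $\alpha_J=0$. By Lemma~\ref{lem:lower}(i), up to
lower terms we may replace $F_\tau(\alpha)$ by $\Phi(\tau+\alpha)$. We absorb
$\Phi$ into $P$, after which $F_\tau=1$ for all nodes.

Now $P$ and $Q$ have degree at most $m_1$, where $m\leq m_1=O(m)$. Put
\[
\ell=\lceil(2m_1+1)/r\rceil=O(m/r),\qquad L=r\ell=O(m).
\]
Using Lemma~\ref{lem:lower}(ii), we change $a_1$ so that
\begin{equation}\label{eq:center}
|a|=K-(n-k)L ,
\end{equation}
and we absorb the resulting power of $x_1$ into the splines. The change in
$a_1$ is $O(m)$, with a constant that does not depend on $C_1$. We choose $C_1$
larger than this constant, so that $a_1$ stays nonnegative.

\smallskip
\emph{Step 2: subdividing the directions outside $J$.}
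Apply Lemma~\ref{lem:split} to the products $P_iQ_i$ in each of the variables
$\xi_{k+1},\ldots,\xi_n$. By operation (c) the factors are again splines with
the same overlap. We obtain $(2r+1)^{n-k}$ sums. In each of them the splines
have degree less than $\ell$ in each of these variables, and
\[
F_\tau(\alpha)=\prod_{j>k}\psi_j(\alpha_j-\alpha_1),
\qquad\psi_j\in\{\Pi_0,\ldots,\Pi_{r-1},\Pi\}.
\]
By Lemma~\ref{lem:lower}(i), up to lower terms we may replace $F_\tau$ by
$\psi(\alpha)=\prod_{j>k}\psi_j(\alpha_j)$.

\smallskip
\emph{Step 3: subdividing the nodes.}
Let $b=\max_\tau\osc_J\tau\leq2m$. So far the splines have kept the overlap
$2b$. Put $s=\lfloor b/(C_0r)\rfloor\leq\ell$. The nodes lie in a grid
$\{-b,\ldots,b\}^{k-1}$, which we cover by $O(r^{k-1})$ disjoint cubes with
$s+1$ points on a side. Split each sum accordingly. There are now
$O(r^{n-1})$ sums in all. It remains to write each of them as a sum of $O(1)$
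terms of the kinds (A), (B) and (C).

Fix one of these sums, and translate by one of its nodes. Its nodes then
satisfy $\norm{\tau}_\infty\leq s$ and $\tau_1=0$, and its splines have overlap
$b\geq C_0s$. Lemma~\ref{lem:divide} gives, for each $i\in J$,
\[
P_iQ_i=P_i^{(0)}Q_i^{(0)}
+\sum_{j=2}^k\mu_j\bigl(P_i^{(j)}Q_i+P_i^{(0)}Q_i^{(j)}\bigr).
\]
All splines here have overlap $4s\geq2\max_\tau\osc_J\tau$. For every node
$\tau$ the polynomial $\mu_j(\tau+\alpha)$ vanishes on $\{\alpha_J=0\}$. Hence
the terms containing $\mu_j$ contribute only lower terms, by
Lemma~\ref{lem:lower}(i). We may thus assume that $P$ and $Q$ have degree
$O(\ell)$ and overlap $C_0\ell$.

\smallskip
\emph{Step 4: enlarging the type.}
The polynomial $\psi$ can still have large degree. We now move its long runs of
consecutive zeros into the factors $c_K$ and $\chi_a$. Let
$J'=J\cup\{j>k:\psi_j\neq\Pi\}$, and define $\sigma,a'\in\N^n$ by
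\[
(\sigma_j,a_j')=
\begin{cases}
(0,\,a_j) & \text{if $j\in J$},\\
(\omega\ell,\,L-\omega\ell-\ell) & \text{if $j>k$ and $\psi_j=\Pi_\omega$},\\
(L,\,0) & \text{if $j>k$ and $\psi_j=\Pi$}.
\end{cases}
\]
Put $K'=K-|\sigma|$. By \eqref{eq:center},
\begin{equation}\label{eq:newcenter}
K'-|a'|=\ell\cdot\#(J'\setminus J).
\end{equation}

Let $j\in J'\setminus J$. By partial fractions, $\psi_j(y)$ is a linear
combination of the polynomials $\Pi(y)/(y-\sigma_j-t)$ with $0\leq t<\ell$.
Each of these is a constant multiple of
\[
y^{\underline{\sigma_j+t}}\;\chi_{a_j'+\ell-1-t}(y-\sigma_j-t),
\]
and $\chi_{a_j'+\ell-1-t}$ is $\chi_{a_j'}$ times a polynomial of degree less
than $\ell$. For $j\notin J'$ we have $\psi_j(y)=y^{\underline{\sigma_j}}$.
Using both identities in \eqref{eq:shift}, we find
\[
c_K(\alpha)\chi_a(\alpha)\psi(\alpha)
=\sum_t\bigl(c_{K'}\,\chi_{a'}\,F'_t\bigr)(\alpha-\sigma-t).
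\]
Here $t$ runs over the vectors supported in $J'\setminus J$ with entries in
$\{0,\ldots,\ell-1\}$, and the $F'_t$ are polynomials of degree $O(\ell)$.

Translate the splines by $\sigma$. This loses no overlap, because
$\sigma_J=0$. With $\beta=\alpha-\sigma-t$ our sum becomes
\begin{equation}\label{eq:last}
x^{-a}\sum_{\tau,t}\sum_{\beta\in Z_J}
c_{K'}(\beta)\chi_{a'}(\beta)F'_t(\beta)\,
P_i^w(\tau+t+\beta)\,Q_i^{\tw}(\tau+t+\beta).
\end{equation}
The new nodes satisfy $\norm{\tau+t}_\infty\leq\ell$. Since $C_0\geq4\cdot2^n$,
Lemma~\ref{lem:extend} extends $P$ and $Q$ to $J'$-splines of degree $O(\ell)$
and overlap $4\ell$. If we replace $Z_J$ by $Z_{J'}$ in \eqref{eq:last}, we get
$x^{a'-a}$ times a multinomial sum of type $J'$, evaluated at an admissible
pair. By \eqref{eq:newcenter} its order is $O(\ell)$. As
$\norm{a'-a}_\infty=O(m)$, this is a term of kind (C).

It remains to account for the terms that were added, those with
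$\beta\in Z_{J'}\setminus Z_J$. In a nonzero term of this sort,
$\beta_j>a_j$ for all $j\in J$, and $|\beta|\leq K'\leq|a|+nL$. Hence
$\norm{\beta-a}_\infty=O(m)$. Its index $i$ lies in $J'\setminus J$, so
$a_i=0$. By Lemma~\ref{lem:few}, the added terms together form one term of kind
(A).
\end{proof}

Lemma~\ref{lem:step} does not use the equation $x_1+\cdots+x_n=1$. That
equation enters through Lemma~\ref{lem:base}, which starts the induction.

\begin{thm}\label{thm:sums}
For every $\epsilon>0$ there is a constant $C=C(n,\epsilon)$ such that every
multinomial sum of order $m$ has a representation of size
$Cm^{n-1+\epsilon}$, depth $C$ and degree $Cm$.
\end{thm}

\begin{proof}
For $1\leq k\leq n$, let $\gamma_k$ be the infimum of those $\epsilon>0$ for
which the statement holds for all sums whose type has at most $k$ elements. Put
$\gamma_0=0$. By Lemma~\ref{lem:base}, every $\gamma_k$ is finite.

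Take $\gamma>\gamma_{k-1}$, $\gamma'>\gamma_n$ and $0<\delta<1$. Apply
Lemma~\ref{lem:step} with $r=\lceil m^\delta\rceil$ to a sum whose type has at
most $k$ elements. Represent the sums of kind (B) with the exponent $\gamma$ and
those of kind (C) with the exponent $\gamma'$. For $k=1$ there are no terms of
kind (B). Compose these representations with the elementary circuits and run
them side by side. We obtain a representation of depth $O(1)$, degree $O(m)$
and size
\[
O\bigl(r^{n-1}m^{n-1+\gamma}+r^{n-1}(m/r)^{n-1+\gamma'}\bigr),
\]
with constants that now depend also on $\gamma$ and $\gamma'$. It follows that
\[
\gamma_k\leq\max\bigl\{\gamma_{k-1}+(n-1)\delta,\ (1-\delta)\gamma_n\bigr\}
\qquad\text{for all $0<\delta<1$}.
\]
Suppose that $\gamma_n>0$. If $\gamma_{k-1}<\gamma_n$, then a small enough
$\delta$ gives $\gamma_k<\gamma_n$. Starting from $\gamma_0=0$ we arrive at
$\gamma_n<\gamma_n$, a contradiction. Hence $\gamma_n=0$.
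\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Take $J=\{1\}$, $a=Ke_1$, the single node $0$, and $F_0=K!$. Let
$P_1=p(\xi_2,\ldots,\xi_n)$, and let $Q_1$ be the polynomial with the conjugate
coefficients. For $z\in(\C^*)^n$ with $\norm{z}=1$ put
\[
w=\Bigl(\frac1{z_1},\frac{z_2}{z_1},\ldots,\frac{z_n}{z_1}\Bigr),
\qquad
\tw=(\bar w_1,-\bar w_2,\ldots,-\bar w_n).
\]
Then $x_1+\cdots+x_n=1$. In \eqref{eq:sum} we have $\alpha_1=0$, so
$\chi_a(\alpha)=1$. With $\beta=(K-|\alpha|,\alpha_2,\ldots,\alpha_n)$ we have
$K!\,c_K(\alpha)x^{\alpha-a}=\binom K\beta|z^\beta|^2$. Thus $G(P,Q)$ is the
left hand side of \eqref{eq:rank}. Take the representation given by
Theorem~\ref{thm:sums}. Its first factor and the conjugate of its second factor
are circuits in $z$ applied to $p$. The change of variables multiplies the
degree by at most $n$.
\end{proof}

We return to completions. Let $\kappa(M,d)$ be the least integer for which
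there is a monomial $g$ with the following property: for every diagonal matrix
$E$ of size at most $M$ whose diagonal entries are Laurent monomials $z^\beta$
with $\norm{\beta}_\infty\leq d$, the matrix $gE$ is polynomial and
$\kappa(gE)\leq\kappa(M,d)$. The same $g$ has to serve for all $E$. In
particular, $g$ is divisible by $(z_1\cdots z_n)^d$.

\begin{prop}\label{prop:kappa}
We have $\kappa(d^{n-1},d)\leq d^{n-1+o(1)}$ as $d\to\infty$.
\end{prop}

\begin{proof}
Put
\[
\varphi(d)=1+\frac{\kappa(d^{n-1},d)}{d^{n-1}},
\qquad
\eta=\limsup_{d\to\infty}\frac{\log\varphi(d)}{\log d}.
\]
Taking $g=(z_1\cdots z_n)^d$ and using Lemma~\ref{lem:rules}(iii) and (iv), we
see that $0\leq\eta\leq1$. We must show that $\eta=0$. Cutting a diagonal matrix
into blocks of size at most $d^{n-1}$ gives, for every $M$,
\begin{equation}\label{eq:blocks}
\kappa(M,d)\leq(M+d^{n-1})\,\varphi(d).
\end{equation}

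Fix $\epsilon,\delta\in(0,1)$. In the rest of the proof constants may depend on
$\epsilon$. Put $r=\lceil d^\delta\rceil$ and $m=\lceil d^{1-\delta}\rceil$, so
that $d\leq rm\leq4d$. Let $M=\dim\sP_m$, which is comparable to $m^{n-1}$. We
first complete monomial multiples of $z_j^KI_M$ for $m\leq K\leq3rm$.

An element of $\sP_m$ is determined by its values at the $M$ points
$\beta'\in\N^{n-1}$ with $|\beta'|\leq m$, and these values are arbitrary. Given
$u\in\C^M$, indexed by these points, let $p\in\sP_m$ be defined by
\[
\binom K\beta^{1/2}z^\beta\,p(\beta')=z_1^Ku_{\beta'},
\qquad\beta=(K-|\beta'|,\beta'),\quad|\beta'|\leq m .
\]
The map $u\mapsto p$ is a circuit of size $M$, depth $1$ and degree $m$. Insert
this $p$ in \eqref{eq:rank}. The right hand side is real, so it equals
$\norm{\frac12(U+V)p}^2-\norm{\frac12(U-V)p}^2$. We get
\begin{equation}\label{eq:gain}
\norm{X_+(z)u}^2=\norm{z_1^Ku}^2+\norm{T(z)u}^2+\norm{X_-(z)u}^2
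\end{equation}
at the points of the sphere with nonzero coordinates. Here $T$ lists the terms
of \eqref{eq:rank} with $|\beta'|>m$. It has $O(d^{n-1})$ rows, and
$(z_1\cdots z_n)^mT$ is polynomial. The $X_\pm$ are circuits of size
$S=O(m^{n-1+\epsilon})$, depth $h=O(1)$ and degree $Cm$. We take $S\geq M$, $h$
and $C$ to be positive integers that do not depend on $K$.

Let $g$ be the monomial in the definition of $\kappa(S,Cm)$. The matrices
$g^hX_\pm$ and $g^hT$ are polynomial, so after multiplication by $|g^h|^2$ the
identity \eqref{eq:gain} holds on the whole sphere. Attach one factor $g$ to
each diagonal matrix in $X_+$. Then Lemma~\ref{lem:rules}(i) and (ii) give
\[
\kappa(g^hX_+)\leq h\,\kappa(S,Cm)+(h+1)S .
\]
By \eqref{eq:gain}, a completion of $g^hX_+$, together with constant multiples
of the rows of $g^hT$ and $g^hX_-$, is a completion of $g^hz_1^KI_M$. Permuting
the coordinates in Theorem~\ref{thm:rank} gives the same conclusion for every
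$z_j$, with the same $g$ and $h$. In view of \eqref{eq:blocks},
\begin{equation}\label{eq:power}
\kappa(g^hz_j^KI_M)=O\bigl(d^{n-1}+m^{n-1+\epsilon}\varphi(Cm)\bigr),
\qquad m\leq K\leq3rm .
\end{equation}
Setting some inputs equal to zero, we get the same bound for smaller identity
matrices.

Now let $E$ be as in the definition of $\kappa(d^{n-1},d)$. The exponents in
$(z_1\cdots z_n)^{d+m}E$ lie between $m$ and $3rm$. Dividing them by $m$ with
remainder, we write
\[
(z_1\cdots z_n)^{d+m}E=E_0E_1\cdots E_n .
\]
Here $E_0$ is diagonal with exponents in $[0,m)$, and for $j\geq1$ the matrix
$E_j$ is diagonal with entries $z_j^{qm}$, $1\leq q\leq3r$. After a permutation,
such an $E_j$ consists of at most $d^{n-1}/M+3r=O(r^{n-1})$ scalar blocks of size
at most $M$. The bound \eqref{eq:power} applies to each block of $g^hE_j$.
Likewise $gE_0$ consists of $O(r^{n-1})$ blocks of size at most $M$, each of which
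has a completion with at most $\kappa(S,Cm)$ rows. By Lemma~\ref{lem:rules}(ii)
and (iii),
\[
\kappa\bigl(g^{nh+1}(z_1\cdots z_n)^{d+m}E\bigr)
=O\bigl(r^{n-1}d^{n-1}+r^{n-1}m^{n-1+\epsilon}\varphi(Cm)\bigr).
\]
The monomial in front of $E$ does not depend on $E$. Therefore
$\varphi(d)=O(r^{n-1}+m^\epsilon\varphi(Cm))$, and so
\[
\eta\leq\max\bigl\{(n-1)\delta,\ \epsilon+(1-\delta)\eta\bigr\}.
\]
If $\eta$ were positive, the choice $\delta<\eta/(n-1)$ and
$\epsilon<\delta\eta$ would contradict this inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\delta>0$ with $n/(n-1+\delta)>n/(n-1)-\epsilon$, and put
$d=\lfloor N^{1/(n-1+\delta)}\rfloor$ and $M=d^{n-1}$. For large $N$,
Proposition~\ref{prop:kappa} gives $\kappa(M,d)+n+1\leq N$. The monomial $g$ in
the definition of $\kappa(M,d)$ has degree at least $d$ and satisfies
$\kappa(gI_M)\leq\kappa(M,d)$. By Proposition~\ref{prop:whitney} there is a
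proper polynomial embedding $\B^n\to\B^N$ of degree at least $d^n$. For large $N$
this exceeds $N^{n/(n-1)-\epsilon}$.
\end{proof}

\begin{remark}
Each use of Lemma~\ref{lem:step} loses a constant factor, and the number of uses
grows as $\epsilon\to0$. The same is true of the recursion in
Proposition~\ref{prop:kappa}. This is why the proof gives the exponent of
$D_n(N)$ but not its exact order of magnitude. We do not know whether
$D_n(N)/N^{n/(n-1)}$ stays bounded away from zero.
\end{remark}

\end{document}
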